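\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\bQ{\bar{\Q}}
\def\Gm{\mathbb{G}_m}
\def\G{\Gamma}
\def\s{\sigma}
\def\cL{{\cal L}}
\def\cP{{\cal P}}
\def\Lie{\mathrm{Lie}\,}
\def\Gal{\mathrm{Gal}}
\def\Hom{\mathrm{Hom}}
\title{Diophantine finiteness over $\Z_p$-extensions\\ for curves with partial complex multiplication}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\begin{abstract}
Let $A$ be an abelian variety over a number field $K$, ordinary at $p$, with multiplication by a CM field one of whose embeddings is absent from the Lie algebra of $A$. We do not assume that $A$ is of CM type or modular. We prove that $A$ has finite rank over all $\Z_p$-extensions of $K$ outside finitely many hyperplanes. In particular, if $K$ contains the $m$-th roots of unity, a curve $y^m=f(x)$ with $3\leq \deg f\leq m$, $m\geq 4$, and ordinary reduction above $p$ has finitely many points over almost every $\Z_p$-extension of $K$. The proof combines multi-variable Iwasawa theory with a non-vanishing theorem for anticyclotomic $p$-adic heights.
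\end{abstract}

Fix a prime $p$ and embeddings of $\bQ$ into $\mathbb{C}$ and $\bQ_p$. Let $K\subset \bQ$ be a number field, and let $A/K$ be a non-zero abelian variety with good ordinary reduction at the primes above $p$. Suppose that a CM field $E$ acts on $A$ through a unital homomorphism
$$E\rightarrow \mathrm{End}_K(A)\otimes \Q.$$
Our standing hypothesis is
$$\mbox{some embedding $\tau:E\rightarrow \bQ$ does not occur in $\Lie A\otimes_K\bQ$.}\qquad\qquad (D)$$
In other words, the signature of $A$ is definite at one archimedean place of $E$. When $[E:\Q]=2\dim A$, it is definite at all of them. In general, the abelian varieties satisfying $(D)$ move in families of arbitrarily large dimension.

Coates and Kim \cite{CK} showed that multi-variable Iwasawa theory yields Diophantine finiteness for curves over $\Q$ with CM Jacobians. They bound a Selmer variety by counting the zeros of one element of an Iwasawa algebra, about which they need to know only that it is non-zero. Their theorem has been extended to solvable covers of the line by Ellenberg and Hast \cite{EH}, and to all curves of genus at least two over $\Q$ by Zehavi \cite{zehavi}. The Diophantine conclusion is in each case contained in Faltings' theorem.

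One would also like Iwasawa theory to give finiteness where Faltings' theorem says nothing, namely at the top of an infinite tower. Mazur conjectured that Mordell--Weil ranks are bounded in the cyclotomic $\Z_p$-extension \cite{mazur1}, and Zarhin and Parshin raised the corresponding question for curves \cite{ZP}. For elliptic curves over $\Q$ and $\Z_p$-extensions of an imaginary quadratic field, Mazur's growth number conjecture \cite{mazur2} predicts bounded rank in every direction except the anticyclotomic one. The classical results of this kind \cite{rohrlich, rubin, kato} use complex multiplication or modularity to obtain $L$-values and an Euler system, and they restrict the base field accordingly. See \cite{lim} for recent work on the growth number conjecture.

In this paper we prove that the rank is bounded in almost every direction, for every $A$ satisfying $(D)$ and every field $K$ as above. The hypothesis will provide, in section 1, an anticyclotomic character
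$$\kappa:G_K\rightarrow \bQ_p.$$
Let $K^{\kappa}$ be the field that it cuts out, and let $K^{cyc}$ be the cyclotomic $\Z_p$-extension. Let $L/K$ be any extension with
$$\G=\Gal(L/K)\simeq \Z_p^d,\qquad L\supset K^{\kappa}K^{cyc},$$
for example the compositum of all $\Z_p$-extensions of $K$. Write $L_n$ for the fixed field of $\G^{p^n}$.

\begin{thm}
There are elements $\gamma_1,\ldots,\gamma_r\in \G$, all different from $1$, such that
$$(\gamma_1-1)\cdots(\gamma_r-1)$$
annihilates $A(L)\otimes \Q$. Moreover, there is a constant $B$ such that for all $n$
$$\mathrm{rank}\, A(L_n)\leq Bp^{(d-1)n}.$$
\end{thm}

The $\Z_p$-extensions of $K$ inside $L$ are the points of the projective space of lines in $\Hom(\G,\Q_p)$. Call such an extension {\em exceptional} if it is fixed by one of the $\gamma_i$. The exceptional extensions thus form a finite union of hyperplanes.

\begin{cor}
If $M\subset L$ is a $\Z_p$-extension of $K$ that is not exceptional, then $A(M)$ has finite rank.
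\end{cor}

\begin{cor}
Suppose $\dim A\geq 2$. Let $X/K$ be a smooth projective curve whose Jacobian has $A$ as a quotient. Then $X(M)$ is finite for every $\Z_p$-extension $M\subset L$ of $K$ that is not exceptional.
\end{cor}

For examples, suppose $\zeta_m\in K$, and let $X$ be the smooth projective model of
$$y^m=f(x),\qquad f\in K[x] \mbox{ squarefree},\quad 3\leq \deg f\leq m,\quad m\geq 4.$$
We will check at the end of section 3 that the Jacobian has a quotient of dimension at least two satisfying $(D)$. So if $X$ has good ordinary reduction above $p$, it has finitely many points over almost every $\Z_p$-extension of $K$. The twisted Fermat curves considered in \cite{CK} are special members of this family. If $p\equiv 1$ modulo $m\deg f$, then $y^m=x^{\deg f}+1$ is ordinary, being a quotient of an ordinary Fermat curve. For such $p$, the condition of ordinarity only asks that the reductions of $f$ avoid a hypersurface.

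Exceptional extensions do occur. The curve $y^4=x^4+1$ is geometrically $X_0(64)$, and it is ordinary for $p\equiv 1 \bmod 4$. The elliptic curves with multiplication by $\Z+p^n\Z[i]$ give it infinitely many points over the compositum of a fixed number field with the anticyclotomic $\Z_p$-extension of $\Q(i)$.

The proof of theorem 0.1 uses no $L$-function, no Euler system, and no assumption on Tate--Shafarevich groups. Away from the zeros of one element of $\Z_p[[\G]]$, every Selmer class deforms in the direction $\kappa$, and so its $\kappa$-height vanishes. This link between heights and Iwasawa modules is due to Schneider \cite{schneider} and Perrin-Riou \cite{PR}. A $p$-adic height is usually a quadratic expression in logarithms of algebraic points. But $\kappa$ involves only those conjugates of $A$ at which the signature is definite, and there the quadratic terms drop out. The analytic subgroup theorem then converts the vanishing of the $p$-adic height into a relation among N\'eron--Tate heights, which is false for most characters of $\G$.

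The idea of using endomorphisms to bring a $p$-adic height within reach of transcendence theory is Bertrand's, who treated CM elliptic curves \cite{bertrand}. For generic non-vanishing of heights on CM abelian varieties by automorphic methods, see \cite{BD}. For a recent application of the $p$-adic subgroup theorem to logarithms of rational points, see \cite{BSW}.

We stress what is not proved. The $\gamma_i$ are not made explicit, and we do not show that $K^{cyc}$ is non-exceptional, so Mazur's original conjecture is not settled here for these $A$. Nor do we show that the Selmer group over $L$ is cotorsion. The argument sees only rational points.

\section{Preliminaries on heights}

Let $A'$ be the dual of $A$, with $E$ acting by transposes. Put $t=2\dim A/[E:\Q]$, and let $a(\tau')$ be the multiplicity of an embedding $\tau'$ in $\Lie A\otimes_K\bQ$. The Hodge decomposition gives $a(\tau')+a(\bar{\tau}')=t$, and the multiplicity of $\tau'$ in $\Lie A'=H^1(A,{\cal O})$ is $t-a(\tau')$. Fix $\tau$ as in $(D)$. For $\s\in G_{\Q}$, the multiplicity of $\tau$ in $\Lie A^{\s}$ is $a(\s^{-1}\tau)$. Define
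$$c_{\s}=\left\{\begin{array}{rl}
1&\mbox{if $\tau$ does not occur in $\Lie A^{\s}$,}\\
-1&\mbox{if $\tau$ does not occur in $\Lie A'^{\s}$,}\\
0&\mbox{otherwise.}\end{array}\right.$$
Thus $c_1=1$.

Let $\tilde{E}$ be the Galois closure of $\tau(E)$. The number $c_{\s}$ is determined by $\s|K$, and also by $\s|\tilde{E}$. It is therefore determined by the restriction of $\s$ to
$$K_0=K\cap \tilde{E}.$$
Complex conjugation is central in $\Gal(\tilde{E}/\Q)$ and changes the sign of $c_{\s}$. Hence $K_0$ is a CM field.

Let $\log$ be the $p$-adic logarithm with $\log p=0$. If $u$ is a unit of $K$ and $u_0$ is its norm to $K_0$, then $u_0/\bar{u}_0$ is a root of unity, so that
$$\sum_{\s:K\rightarrow \bQ}c_{\s}\log \s(u)=\frac12\sum_{\s:K_0\rightarrow \bQ}c_{\s}\log \s(u_0/\bar{u}_0)=0.$$
Consequently there is a unique continuous homomorphism $\kappa$ from the id\`ele class group of $K$ to $\bQ_p$ that is unramified outside $p$ and is given on $({\cal O}_K\otimes\Z_p)^*$ by
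$$x\mapsto \sum_{\s}c_{\s}\log \s(x).$$
We also regard $\kappa$ as a homomorphism on $G_K$. It factors through $\G$, by the choice of $L$.

Denote by $\cL\subset \bQ_p$ the $\bQ$-span of the logarithms of non-zero algebraic numbers. Let $F/K$ be finite, and let $\kappa_w$ be the component of $\kappa\circ N_{F/K}$ at a finite place $w$. Then
$$\kappa_w(x)=\sum_{\s|w}c_{\s}\log\s(x)+b_w\,\mathrm{ord}_w(x),\qquad b_w\in\cL.\qquad\qquad (1)$$
The sum is over the embeddings $\s:F\rightarrow\bQ\subset\bQ_p$ inducing $w$, and is empty for $w\nmid p$. To see that $b_w\in \cL$, apply the product formula to an element of $F^*$ whose divisor is a non-zero multiple of $w$.

Let $\cP\rightarrow A\times A'$ be the Poincar\'e biextension. Its restriction to $A\times\{Q\}$ is the extension $G_Q$ of $A$ by $\Gm$ with class $Q$. Its restriction to $\{P\}\times A'$ is the extension $G'_P$ of $A'$ with class $P$. We use the same notation for the conjugates of $A$. Since the reduction is good, each $\cP^{\s}$ extends over the valuation ring of $\bQ_p$, and we may speak of its integral points. Every point becomes integral after multiplication by a rational power of $p$. The logarithm maps of $G_Q$ and $G'_P$ are defined on integral points. We call a linear form on $\Lie G_Q$ or $\Lie G'_P$ {\em normalized} if it restricts to the standard coordinate on $\Lie\Gm$.

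Let
$$h_F:A(F)\times A'(F)\rightarrow\bQ_p$$
be the canonical pairing of Mazur and Tate \cite{MT} attached to $\kappa\circ N_{F/K}$.

\begin{lem}
For each $\s:F\rightarrow\bQ$ there is a function $\psi_{\s}$ on the integral points of $\cP^{\s}(\bQ_p)$ with the following properties.

(a) On each of the groups $G_Q$ and $G'_P$, it is the composite of the logarithm with a normalized $\bQ_p$-linear form.

(b) Let $P\in A(F)$ and $Q\in A'(F)$, and let $e_{\s}\in\cP^{\s}(\bQ)$ be any integral point above $(\s P,\s Q)$. Then
$$h_F(P,Q)\equiv\sum_{\s:F\rightarrow\bQ}c_{\s}\psi_{\s}(e_{\s})\pmod{\cL}.$$
\end{lem}
{\em Proof.} We unwind the construction in \cite{MT}. Because the reduction is ordinary, the formal completion of $\cP^{\s}$ has a unique trivialization as a biextension. Every point of $A^{\s}(\bQ_p)$ or $A'^{\s}(\bQ_p)$ has a multiple in the formal group. So the logarithm of the trivialization extends uniquely to a function $\psi_{\s}$ on $\cP^{\s}(\bQ_p)$ that is additive for both group laws and satisfies
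$$\psi_{\s}(xe)=\log x+\psi_{\s}(e)\qquad (x\in\bQ_p^*).$$
On $G_Q$ and $G'_P$ it is a homomorphism given near the origin by a power series. This proves (a).

By definition, $h_F(P,Q)$ is the sum over $w$ of the canonical $\kappa_w$-splittings, evaluated at one point $e\in\cP(F)$ above $(P,Q)$. The splitting depends linearly on $\kappa_w$. The one attached to $\mathrm{ord}_w$ has rational values, and the one attached to $\log\circ\,\s$ is $e\mapsto\psi_{\s}(\s e)$. Since $e_{\s}$ and $\s e$ differ by an element of $\bQ^*$, (b) follows from (1). $\Box$
\medskip

From now on, a character of $\G$ is a continuous homomorphism $\chi:\G\rightarrow\bQ^*$ of finite order. Let $F_{\chi}$ be the fixed field of its kernel. Write $A^{\chi}$ for the $\chi$-eigenspace in $A(F_{\chi})\otimes\bQ$, and $A^{\chi,\tau'}$ for the subspace on which $E$ acts by $\tau'$. The same notation applies to $A'$. Galois groups act on points and not on coefficients, and all pairings are extended $\bQ$-bilinearly. Let $\Lambda=\Z_p[[\G]]$.

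\begin{lem}
The dimension of $A^{\chi}$ is bounded independently of $\chi$. There is a non-zero $\theta\in\Lambda$ such that $h_{F_{\chi}}$ vanishes on $A^{\chi}\times A'^{\chi^{-1}}$ whenever $\chi(\theta)\neq0$.
\end{lem}
{\em Proof.} Let $T=T_pA$, and for $v|p$ let $T_v^-$ be the Tate module of the reduction of $A$. Let $S$ be the set of primes of $K$ dividing $p$ or of bad reduction. Consider the Selmer complex
$$C=\mathrm{Cone}\Big(R\G(G_{K,S},T\otimes\Lambda)\rightarrow\bigoplus_{v|p}R\G(K_v,T_v^-\otimes\Lambda)\Big)[-1],$$
where $G_K$ acts on $\Lambda$ through the inverse of the tautological character. We use two standard facts.

(i) The complex $C$ is represented by a bounded complex of finite free $\Lambda$-modules, and its formation commutes with specialization of the coefficients \cite{nekovar2}. (The field $K$ is totally imaginary, so $p=2$ causes no difficulty.)

(ii) Let $C_{\chi}$ be the specialization of $C$ along $\chi:\Lambda\rightarrow\bQ_p$. Then $H^1(C_{\chi})$ is the $\chi$-part of the rational $p$-adic Selmer group of $A/F_{\chi}$, and $H^2(C_{\chi})$ is dual to the $\chi^{-1}$-part of that of $A'/F_{\chi}$. The first-order deformation
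$$\chi_{\epsilon}:\Lambda\rightarrow\bQ_p[\epsilon]/(\epsilon^2),\qquad \gamma\mapsto\chi(\gamma)(1+\kappa(\gamma)\epsilon)$$
gives a connecting map $\beta:H^1(C_{\chi})\rightarrow H^2(C_{\chi})$. The pairing that $\beta$ induces on $A^{\chi}\times A'^{\chi^{-1}}$ is $h_{F_{\chi}}$, up to a non-zero constant. This is the comparison of the algebraic and canonical heights for good ordinary reduction (\cite{nekovar2}, 11.1--11.3, with \cite{nekovar1}; see also \cite{schneider}), applied over $F_{\chi}$ and decomposed by Shapiro's lemma. No local conditions are needed away from $p$, since the local cohomology of $T\otimes\Q_p$ vanishes there.

The first assertion follows from (i) and the injection of $A^{\chi}\otimes_{\bQ}\bQ_p$ into $H^1(C_{\chi})$. Since $\Lambda$ is a Noetherian domain, we can choose $\theta\neq0$ so that all the cohomology modules of $C[1/\theta]$ are free. Then $C[1/\theta]$ is homotopy equivalent to a complex of free modules with zero differential. If $\chi(\theta)\neq0$, then $\chi_{\epsilon}$ factors through $\Lambda[1/\theta]$, and so $\beta=0$. $\Box$

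\section{Preliminaries on logarithms}

We will use the $p$-adic form of W\"ustholz's analytic subgroup theorem (\cite{matev}, \cite{FP}):
\begin{quote}
Let $G$ be a commutative algebraic group over $\bQ$, and let $e\in G(\bQ)$ lie in a compact subgroup of the points of $G$ over a finite extension of $\Q_p$. If a $\bQ$-linear form $\ell$ on $\Lie G$ satisfies $\ell(\log e)=0$, then a non-zero multiple of $e$ lies in a connected algebraic subgroup $H$, defined over $\bQ$, with $\ell(\Lie H)=0$.
\end{quote}
Denote by $\langle\ ,\ \rangle$ the absolute N\'eron--Tate pairing between the $\bQ$-points of an abelian variety and those of its dual. The next lemma passes from a $p$-adic relation to an archimedean one.

\begin{lem}
For $i$ in a finite set, let $B_i/\bQ$ be an abelian variety, $R_i\in B_i(\bQ)$, and $R_i'$ a $\bQ$-point of the dual. Let $G_i$ be the extension of $B_i$ by $\Gm$ with class $R'_i$. Let $e_i\in G_i(\bQ)$ be a point above $R_i$ lying in a compact subgroup, and let $\ell_i$ be a normalized $\bQ$-linear form on $\Lie G_i$. Suppose that
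$$\sum_iz_i\,\ell_i(\log e_i)\in\cL$$
for some $z_i\in\bQ$. Let $Y\subset\prod B_i$ be the smallest abelian subvariety containing a non-zero multiple of $(R_i)$. Then
$$\sum_iz_i\langle S_i,R_i'\rangle=0\qquad\mbox{for all }(S_i)\in Y(\bQ).$$
\end{lem}
{\em Proof.} Write the given element of $\cL$ as $\sum_{j=1}^kb_j\log\alpha_j$ with $b_j,\alpha_j$ algebraic. After multiplying by rational powers of $p$, we may take the $\alpha_j$ to be units in $\bQ_p$. Put
$$G=\prod_iG_i\times\Gm^k,\qquad e=((e_i),(\alpha_j)),\qquad \ell=\sum_iz_i\ell_i-\sum_jb_jx_j,$$
where the $x_j$ are the coordinates on $\Lie \Gm^k$. Then $\ell(\log e)=0$. Let $H$ be the subgroup supplied by the theorem. Its image $\bar{H}$ in $\prod B_i$ contains $Y$.

Let $D$ be the maximal torus of $G$, a product of copies of $\Gm$ indexed by the $i$ and the $j$. Suppose that a character $\nu=((\nu_i),(\nu_j))$ of $D$ is trivial on $H\cap D$. Then it extends to $HD$, which is the inverse image of $\bar{H}$ in $G$. Hence the push-out of $G$ along $\nu$ splits over $\bar{H}$. The class of this push-out is $(\nu_iR_i')$. By functoriality of the N\'eron--Tate pairing,
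$$\sum_i\nu_i\langle S_i,R'_i\rangle=0\qquad\mbox{for all }(S_i)\in\bar{H}(\bQ).$$
Now the restriction of $\ell$ to $\Lie D$ is $((z_i),(-b_j))$. It vanishes on $\Lie(H\cap D)$, so it is a $\bQ$-linear combination of the differentials of such characters $\nu$. The lemma follows. $\Box$
\medskip

Choose a finite Galois extension $K'/\Q$ containing $K$ over which all homomorphisms among the abelian varieties $A^{\s}$ and $A'^{\s}$ are defined. An abelian subvariety of a product of copies of these varieties is the image of an endomorphism, so it too is defined over $K'$. It will be important that $K'$ does not depend on $\chi$. For $\s\in G_{\Q}$, put
$$\chi^{\s}(g)=\chi(\s^{-1}g\s),\qquad g\in G_{K'}.$$
This character of $G_{K'}$ depends on $\s$ only through $\s|K$.

\begin{prop}
Suppose that $A^{\chi,\tau}\neq0$ and that $h_{F_{\chi}}$ vanishes on $A^{\chi}\times A'^{\chi^{-1}}$. Then there are $\s,\s'\in G_{\Q}$ such that $\chi^{\s}\chi^{\s'}=1$.
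\end{prop}
{\em Proof.} Put $F=F_{\chi}$. The N\'eron--Tate pairing between $A(F)\otimes\mathbb{C}$ and $A'(F)\otimes\mathbb{C}$ is perfect and Galois invariant, and the two actions of $E$ are adjoint under it. So we can choose
$$P=\sum_jx_jP_j\in A^{\chi,\tau},\qquad Q=\sum_ky_kQ_k\in A'^{\chi^{-1},\tau}$$
with $\langle P,Q\rangle\neq0$. Here $P_j\in A(F)$, $Q_k\in A'(F)$, and $x_j,y_k\in\bQ$. For each $\s:F\rightarrow\bQ$, choose an integral algebraic point $e_{\s jk}$ of $\cP^{\s}$ above $(\s P_j,\s Q_k)$. Since $h_F(P,Q)=0$, lemma 1.1(b) gives
$$\sum_{\s}c_{\s}\sum_{j,k}x_jy_k\,\psi_{\s}(e_{\s jk})\in\cL.\qquad\qquad(2)$$

Suppose $c_{\s}=1$. The logarithm
$$A^{\s}(\bQ)\otimes\bQ\rightarrow\Lie A^{\s}\otimes\bQ_p$$
is $\bQ$-linear and commutes with $E$, and the target has no $\tau$-eigenvector. Therefore
$$\sum_jx_j\log(\s P_j)=0.\qquad\qquad(3)$$
For each $k$, choose a normalized form $\ell_{\s k}$ on $\Lie G_{\s Q_k}$ that is defined over $\bQ$. Two normalized forms differ by a form on $\Lie A^{\s}$. So by lemma 1.1(a) there is a $\bQ_p$-linear form $\lambda_{\s k}$, independent of $j$, with
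$$\psi_{\s}(e_{\s jk})=\ell_{\s k}(\log e_{\s jk})+\lambda_{\s k}(\log\s P_j).$$
We know nothing about the coefficients of $\lambda_{\s k}$, but (3) removes this term:
$$\sum_{j,k}x_jy_k\,\psi_{\s}(e_{\s jk})=\sum_{j,k}x_jy_k\,\ell_{\s k}(\log e_{\s jk}).$$

Suppose $c_{\s}=-1$. Then $\sum_ky_k\log(\s Q_k)=0$ for the same reason. We now regard $e_{\s jk}$ as a point of $G'_{\s P_j}$ above $\s Q_k$. The same argument gives
$$\sum_{j,k}x_jy_k\,\psi_{\s}(e_{\s jk})=\sum_{j,k}x_jy_k\,\ell'_{\s j}(\log e_{\s jk}),$$
with normalized forms $\ell'_{\s j}$ on $\Lie G'_{\s P_j}$ defined over $\bQ$.

The remaining $\s$ do not appear in (2). Hence (2) is a relation of the kind treated in lemma 2.1. The indices are the triples $i=(\s,j,k)$ with $c_{\s}\neq0$, the coefficients are $z_i=c_{\s}x_jy_k$, and
$$(B_i,R_i,R'_i)=\left\{\begin{array}{ll}(A^{\s},\s P_j,\s Q_k)&\mbox{if }c_{\s}=1,\\
(A'^{\s},\s Q_k,\s P_j)&\mbox{if }c_{\s}=-1.\end{array}\right.$$
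The subvariety $Y$ of that lemma is defined over $K'$. So for every $g\in G_{K'}$ it contains a non-zero multiple of $(gR_i)$, and we obtain
$$\sum_{c_{\s}=1}\langle g\s P,\s Q\rangle=\sum_{c_{\s}=-1}\langle \s P,g\s Q\rangle.$$
We have $g\s P=\chi^{\s}(g)\s P$ and $g\s Q=\chi^{\s}(g)^{-1}\s Q$. Also $\langle\s P,\s Q\rangle=\langle P,Q\rangle\neq0$. It follows that
$$\sum_{c_{\s}=1}\chi^{\s}=\sum_{c_{\s}=-1}(\chi^{\s})^{-1}$$
as functions on $G_{K'}$. The sum on the left is not empty. By linear independence of characters, each of its terms also occurs on the right. $\Box$

\section{Proofs}

We need a theorem of Monsky \cite{monsky}: the characters at which a non-zero element of $\Lambda$ vanishes lie in finitely many sets of the form
$$\{\chi\ |\ \chi(\gamma)=\zeta\},$$
with $\gamma\in\G\setminus\{1\}$ and $\zeta$ a root of unity. After replacing $\gamma$ by a power, we may take $\zeta=1$.
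\medskip

{\em Proof of theorem 0.1.} Apply Monsky's theorem to the element $\theta$ of lemma 1.2. This gives a finite list of non-trivial elements of $\G$ such that every $\chi$ with $\chi(\theta)=0$ kills one of them.

Next, fix $g\in G_{K'}$ whose image under the $p$-adic cyclotomic character has infinite order. For $\s,\s'$ in a set of representatives of $G_{\Q}/G_K$, add to the list the image in $\G$ of
$$(\s^{-1}g\s)(\s'^{-1}g\s').$$
The cyclotomic character has the same value on this element as on $g^2$. Since $L\supset K^{cyc}$, its image in $\G$ is not trivial. Let $\gamma_1,\ldots,\gamma_r$ be the whole list.

Suppose $A^{\chi,\tau}\neq0$. If $\chi(\theta)=0$, then $\chi$ kills an element of the first kind. If $\chi(\theta)\neq0$, then lemma 1.2 and proposition 2.2 give $\chi^{\s}(g)\chi^{\s'}(g)=1$ for some $\s,\s'$, so $\chi$ kills an element of the second kind.

Now suppose only that $A^{\chi}\neq0$, and choose $\tau'$ with $A^{\chi,\tau'}\neq0$. Take $s\in G_{\Q}$ with $s\tau'=\tau$, and let it act on the coefficients of $A(F_{\chi})\otimes\bQ$. We find that $A^{s\circ\chi,\tau}\neq0$. The characters $\chi$ and $s\circ\chi$ have the same kernel, so again $\chi$ kills some $\gamma_i$. Since
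$$A(L)\otimes\bQ=\bigoplus_{\chi}A^{\chi},$$
the product of the $\gamma_i-1$ annihilates $A(L)\otimes\Q$.

Finally, for fixed $\gamma\neq1$, the number of characters of $\G/\G^{p^n}$ that kill $\gamma$ is $O(p^{(d-1)n})$. Together with the bound on $\dim A^{\chi}$ in lemma 1.2, this gives the bound on the rank. $\Box$
\medskip

{\bf Remark:} The cyclotomic direction served only to show that the relations $\chi^{\s}\chi^{\s'}=1$ are non-trivial conditions on $\chi$. It is not needed if $\Hom_{\bQ}(A^{\s},A^{\s'})=0$ whenever $c_{\s}=1$ and $c_{\s'}=-1$. In that case the subvariety $Y$ in the proof of proposition 2.2 is the product of its two parts, indexed by $c_{\s}=1$ and by $c_{\s}=-1$. Lemma 2.1 then gives $\sum_{c_{\s}=1}\langle\s P,\s Q\rangle=0$, which is false. So theorem 0.1 holds for $L=K^{\kappa}$. If, moreover, $p$ splits completely in $K_0$, then $\kappa$ has values in $\Q_p$, and $A$ has finite rank over the specific anticyclotomic $\Z_p$-extension $K^{\kappa}$.
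\medskip

{\em Proof of corollary 0.2.} Each $\gamma_i$ has non-trivial image in $\Gal(M/K)\simeq\Z_p$, and so topologically generates an open subgroup. Let $F$ be the fixed field of the intersection of these subgroups. By theorem 0.1, every character occurring in $A(M)\otimes\bQ$ kills some $\gamma_i$, and hence factors through $\Gal(F/K)$. Thus
$$A(M)\otimes\Q=A(F)\otimes\Q,$$
which has finite dimension by the Mordell--Weil theorem. $\Box$
\medskip

{\em Proof of corollary 0.3.} Let $g_X\geq2$ be the genus of $X$ and $\omega$ its canonical class. Compose the map $x\mapsto(2g_X-2)[x]-\omega$ with the projection from the Jacobian to $A$. The resulting map $X\rightarrow A$ is defined over $K$, and the differences of points of its image generate $A$. Since $\dim A\geq2$, the image is a curve that is not a translate of an abelian subvariety. By the Mordell--Lang theorem (\cite{faltings}, \cite{hindry}), such a curve has finite intersection with every subgroup of $A(\bQ)$ of finite rank. Corollary 0.2 allows us to apply this to $A(M)$. The map has finite fibers, so $X(M)$ is finite. $\Box$
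\medskip

It remains to check the examples. Let $X$ be $y^m=f(x)$ as in the introduction, and put $k=\deg f$. Let $\delta$ be the automorphism $y\mapsto\zeta_my$. Take $A$ to be the quotient of the Jacobian by the image of $\Phi_m(\delta)$, where $\Phi_m$ is the cyclotomic polynomial. Then $E=\Q(\zeta_m)$ acts on $A$.

The map $x:X\rightarrow\mathbb{P}^1$ has $b=m$ branch points if $k=m$, and $b=k+1$ otherwise. In both cases $b\geq4$. Each primitive $m$-th root of unity occurs $b-2$ times as an eigenvalue of $\delta$ on $H^1(X)$. Hence
$$\dim A=\varphi(m)(b-2)/2\geq2.$$

A differential in the $\zeta_m^{-1}$-eigenspace of $\delta$ that is regular on the affine curve has the form $q(x)\,dx/y$ with $q$ a polynomial. Let $e=m/\gcd(m,k)$ be the ramification index at infinity. For $q\neq0$, the order of this differential at a point at infinity is
$$e\Big(\frac{k}{m}-\deg q-1\Big)-1<0.$$
So $\zeta_m^{-1}$ is not an eigenvalue of $\delta$ on $H^0(X,\Omega^1)$, and $A$ satisfies $(D)$.

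\end{document}
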